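\documentclass[a4paper,11pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\MM}{\mathbb{M}}

\title{Expansions of $p$-adic fields which do not define the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a dichotomy for arbitrary expansions of a $p$-adic field. Either the set of integers is definable, and with it every closed set, or every set definable in the open core has interior or is nowhere dense. This is the $p$-adic form of the main conjecture of Miller's tameness programme. For expansions of $\Q_p$ of the second kind we also show that, in the open core, Hausdorff and Assouad dimension agree with the dimension given by coordinate projections, and every definable function is generically strictly differentiable.
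\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a finite extension of $\Q_p$ and let $M$ be an expansion of the field $K$ in any language. ``Definable'' means definable with parameters, and refers to $M$ unless another structure is named. The \emph{open core} $M^\circ$ is the structure on $K$ with a predicate for each closed definable subset of each $K^n$. It defines the field operations, and it has the same definable sets as $M$ when $M$ is obtained from the field by adding closed sets, open sets or continuous functions $K^n\to K$. A structure on $K$ is \emph{noiseless} if each of its definable sets has interior or is nowhere dense. We determine exactly when $M^\circ$ is noiseless.

Open cores were introduced by Miller and Speissegger in \cite{MS} and studied further by Dolich, Miller and Steinhorn in \cite{DMS}. In \cite{BH} Boxall and Hieronymi took the subject beyond ordered structures. They gave criteria for an expansion to define the same open sets as a given reduct, and applied them to henselian fields. Such criteria describe the open core when a well understood reduct is at hand, and one of them, \cite[Corollary 3.2]{BH}, assumes that the reduct is noiseless. Behind them lies the question of what can be said about an open core in general. For expansions of the real field, the main conjecture of Miller's programme \cite{Mi} is that the open core is noiseless unless $\Z$ is definable (see \cite[Conjecture 1]{W}). Building on Hieronymi's theorem \cite{H}, the papers \cite{FHW} and \cite{HM} obtain the conjectured conclusion, and the equality of various dimensions, for continuous definable images of closed definable sets.

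For $\Q_p$, the general tameness results known to us all need a model-theoretic hypothesis. Walsberg \cite{W} proved that NIP expansions have noiseless open core. And\'ujar Guerrero \cite{AG} proved that in the open core of an NTP$_2$ expansion every definable set is even a Boolean combination of closed sets. Dimension theory and generic differentiability are known for $P$-minimal expansions \cite{HaM,KL,J}. In the other direction, Mariaule \cite{Ma2} showed that certain expansions by two discrete multiplicative groups interpret arithmetic.

We write $v$ for the valuation, $\OO$ for the valuation ring, $\pi$ for a uniformiser and $q$ for the size of the residue field. We normalise so that $v(\pi)=1$ and put $v(x)=\min_i v(x_i)$ for $x\in K^n$. The value group is denoted by $\Gamma$. When we ask whether $\Z$ is definable, we always mean the subring of $K$. A \emph{ball of level $m$} in $K^n$ is a coset of $\pi^m\OO^n$, and $\ell(B)$ is the level of $B$. A sub-ball of $B$ has \emph{depth} $k$ if its level is $\ell(B)+k$. The sub-balls of depth one are the \emph{children} of $B$. Since $\OO$ is definable in the field, we may quantify over balls and over $\Gamma$. A set is \emph{constant on} $B$ if it contains $B$ or is disjoint from $B$. Two assumptions will appear.\\

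\noindent Assumption (I): $\Z$ is not definable in $M$.\\

\noindent Assumption (II): no proper subfield of $K$ containing $\Q_p$ is definable in $M$.\\

Assumption (II) is vacuous for $K=\Q_p$, and it can always be arranged by changing the field. Let $F$ be a definable subfield of least degree over $\Q_p$ and let $d=[K:F]$. The structure $M_F$ induced on $F$ satisfies (II), and it satisfies (I) if $M$ does. A basis of $\OO$ over $\OO\cap F$ identifies $K^n$ with $F^{dn}$, definably and homeomorphically. The balls of $F^{dn}$ become the balls of $K^n$ whose level is divisible by the ramification index of $K/F$.

Our main result, Theorem \ref{main}, says that $M^\circ$ is noiseless if and only if (I) holds, and that otherwise $M$ defines every closed set. It rests on Theorem \ref{porous}, a uniform porosity theorem for all definable families of closed sets. Assumption (I) is much weaker than NTP$_2$: it allows, for instance, arbitrary structure on the value group (Corollary \ref{gamma}). Under (I) and (II) we show that sets definable in $M^\circ$ have a good dimension theory, that their dimension equals their Hausdorff and Assouad dimensions, and that functions definable in $M^\circ$ are generically strictly differentiable (Theorems \ref{dim}, \ref{assouad} and \ref{diff}).

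Section 2 deals with quantifier alternations, by a short argument which depends on the total disconnectedness of $K$. The main work is in Section 3 and Theorem \ref{porous}. Over the reals one extracts definable points from a closed set by taking endpoints of complementary intervals. A $p$-adic ball has no distinguished point, so we construct approximate coordinates from local patterns which recur at many places. Section 4 contains the dichotomy, Section 5 the results on dimension and differentiability, and Section 6 some examples.

\section{Sets definable in the open core}

Neither assumption is needed in this section.

\begin{defn}
A \emph{ranking} of $\OO^n$ is a definable family $(\preceq_m)_{m\in\Gamma_{\geq0}}$ of total preorders on $\OO^n$ such that the classes of each associated equivalence relation $\sim_m$ are open. Its \emph{atoms} are the classes of $\bigcap_m\sim_m$. A subset of $\OO^n$, definable or not, is \emph{ranked} if it is a union of atoms of some ranking.
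\end{defn}

By compactness each $\sim_m$ has finitely many classes, all clopen. Two rankings can be combined lexicographically, and the new atoms are the non-empty intersections of the old ones. Rankings can also be pulled back along coordinate projections, among which we count permutations of coordinates.

\begin{lem}\label{project}
Let $\rho:\OO^n\to\OO^{n'}$ be a coordinate projection. For every ranking of $\OO^n$ there is a ranking of $\OO^{n'}$ such that the image under $\rho$ of each atom of the first is a union of atoms of the second.
\end{lem}

\begin{proof}
Replace $\preceq_m$ by the preorder which compares $x$ and $y$ according to $\preceq_i$ for the least $i\leq m$ with $x\not\sim_i y$, and makes them equivalent if there is no such $i$. The atoms are unchanged, and now $\sim_{m+1}$ refines $\sim_m$.

Let $S_m(y)$ be the set of $\sim_m$-classes which meet $\rho^{-1}(y)$. Put $y\preceq'_m y'$ if $S_m(y)=S_m(y')$ or the $\preceq_m$-least class in their symmetric difference belongs to $S_m(y)$. This is a total preorder. It is definable uniformly in $m$, because we can quantify over classes by means of representatives. The map $\rho$ takes clopen sets to clopen sets, so $S_m$ is locally constant. Hence $(\preceq'_m)$ is a ranking.

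An atom $A$ of the first ranking is a decreasing intersection of $\sim_m$-classes $A_m$. By compactness $\rho(A)=\bigcap_m\rho(A_m)$, and each $\rho(A_m)$ is a union of $\sim'_m$-classes.
\end{proof}

Let $M^\sharp$ be the expansion of $M^\circ$ by all ranked sets.

\begin{thm}\label{ranked}
Every subset of $\OO^n$ which is definable in $M^\sharp$ is ranked. In particular this holds for those definable in $M^\circ$.
\end{thm}

\begin{proof}
A closed definable $X\subseteq\OO^n$ is ranked: let $\preceq_m$ put $X+\pi^m\OO^n$ before its complement. The ranked sets are closed under Boolean operations and under preimages by coordinate projections. By Lemma \ref{project} they are also closed under images. So they are exactly the definable sets of a structure $R$ which expands the ring $\OO$.

For $X\subseteq K^n$ let
\[\widetilde X=\{(x,y)\in\OO^n\times(\OO\setminus\{0\})^n:(x_1/y_1,\dots,x_n/y_n)\in X\}.\]
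If $X$ is closed and definable in $M$, then $\widetilde X$ is a difference of two closed definable sets, so it is definable in $R$. The same conclusion is clear if $X$ is ranked. By induction on formulas, $\widetilde X$ is definable in $R$ whenever $X$ is definable in $M^\sharp$. If $X\subseteq\OO^n$, we recover $X$ from $\widetilde X$ by setting $y=(1,\dots,1)$.
\end{proof}

\section{Defining the integers}

We begin with a standard fact. It holds because $t^{\Z}(1+\pi^w\OO)$ has some finite index $N$ in $K^\times$, and so is a finite union of cosets of the group of $N$th powers.

\begin{fact}\label{ac}
Fix $t\in K^\times$ with $v(t)>0$ and fix $w\geq1$. The sets $t^m(1+\pi^w\OO)$ are definable in the field, uniformly in $m\in\Gamma$.
\end{fact}

\begin{lem}\label{groups}
(1) Let $\Lambda$ be a closed subgroup of $\OO^n$. If the groups $\Lambda+p^k\OO^n$, for $k\geq1$, all belong to one definable family, then $\Lambda$ is definable.

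(2) Under assumption (II), every non-zero definable compact subgroup of $(K,+)$ is open.

(3) Under assumption (II), for every definable family of compact open subsets of $K$ there is $C<\omega$ such that, for every member $Y$ and every $t\in K$,
\[Y+t=Y\quad\text{implies}\quad Y+\pi^Ct\OO=Y.\]
\end{lem}

\begin{proof}
Compact subgroups of $K^n$ are finitely generated $\Z_p$-modules. In (1), $\Lambda$ is the intersection of those members of the family which are closed subgroups containing a fixed finite set of generators of $\Lambda$.

For (2), let $\Lambda$ be such a subgroup of least rank and let $V=\Q_p\Lambda$. If $x\Lambda\cap\Lambda\neq0$ then this intersection has the same rank as $\Lambda$, so $xV=V$. Conversely $xV=V$ implies $x\Lambda\cap\Lambda\neq0$. Hence the subfield $\{x:xV\subseteq V\}$ is definable. By (II) it equals $K$. So $V=K$, and the least rank is $d=[K:\Q_p]$.

For (3), the stabilisers $T=\{t:Y+t=Y\}$ of the non-empty members form a definable family of compact open subgroups. Each has the form $\bigoplus_{s=1}^d p^{a_s}\Z_pe_s$, where $e_1,\dots,e_d$ is a $\Z_p$-basis of $\OO$ and $a_1\leq\dots\leq a_d$. Since $p^{a_d}\OO\subseteq T\subseteq p^{a_1}\OO$, it is enough to bound $a_d-a_1$. Suppose there is no bound. Then there are $r<d$ and a sequence of stabilisers along which $a_{r+1}-a_r\to\infty$ and the bases converge. Let $\Lambda$ be the $\Z_p$-span of the first $r$ vectors of the limit basis. For each $k$, and $T$ far enough along the sequence,
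\[(p^{-a_r}T\cap\OO)+p^k\OO=\Lambda+p^k\OO.\]
So $\Lambda$ is definable by (1). This contradicts (2).
\end{proof}

The next lemma says that an asymmetric pattern in a ball lets us name its children.

\begin{lem}\label{label}
Fix $w\geq1$. Consider a definable family of pairs $(B,Y)$, where $B$ is a ball in $K$ and $Y$ is a union of sub-balls of $B$ of depth $w$, such that $Y+t\neq Y$ whenever $v(t)=\ell(B)$. Then one can definably assign to each pair a bijection between the children of $B$ and the residue field.
\end{lem}

\begin{proof}
Choose one representative from each translation orbit of subsets of the finite group $\OO/\pi^w\OO$. Consider the maps $g:\OO\to B$ given by $g(x)=a+tx$, with $a\in B$ and $t\in\pi^{\ell(B)}(1+\pi^w\OO)$. They form a definable family by Fact \ref{ac}. For some of them $g^{-1}(Y)$, read modulo $\pi^w$, is a chosen representative. If $g$ and $g'$ are two of these, then $g^{-1}g'$ acts on $\OO/\pi^w\OO$ as a translation preserving that representative. By hypothesis it is a translation by a non-unit. So $g$ and $g'$ induce the same bijection from $\OO/\pi\OO$ to the children of $B$.
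\end{proof}

\begin{defn}
$M$ \emph{has landmarks} if there are $N<\omega$ and one formula with the following property. For every $k<\omega$ there are parameters with which the formula assigns, to each ball $B\subseteq\OO$ of level at most $k$, a non-empty set of at most $N$ sub-balls of $B$ of depth $k$. These sub-balls are the \emph{landmarks} of $B$.
\end{defn}

For each $k$ this is a first-order condition. So it is enough to find the parameters in an elementary extension.

\begin{lem}\label{landmarks}
If $M$ has landmarks then $\Z$ is definable.
\end{lem}

\begin{proof}
Let $w=v(N!)+1$ and take parameters for some $k\geq w$. Let $Y_B$ be the union of the sub-balls of $B$ of depth $w$ which contain a landmark of $B$. There are between $1$ and $N$ of these. If $Y_B+t=Y_B$, then $v(it)\geq\ell(B)+w$ for some $i$ with $1\leq i\leq N$, and so $v(t)>\ell(B)$. Lemma \ref{label} therefore labels the children of every ball $B\subseteq\OO$ of level at most $k$, by a formula which does not depend on $k$. For $x\in\OO$ and $0\leq i\leq k$, let the \emph{digit} $\delta_i(x)$ be the label of the ball of level $i+1$ around $x$. Every string of $k+1$ digits occurs, and two points are congruent modulo $\pi^l$, for $l\leq k$, if and only if their first $l$ digits agree.

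Let $l\geq1$ and $A\subseteq\OO/\pi^l\OO$. Take $k\geq\max(w,lq^l)$. Choose $c$ whose digits begin with the $l$-digit strings of the members of $A$, one after another. Choose $c'$ with digit $1$ where these strings start and digit $0$ elsewhere. Then the class of $x$ is in $A$ if and only if there is $m$ with $0\leq m\leq k$ such that $\delta_m(c')=1$ and $\delta_i(x)=\delta_{m+i}(c)$ for all $i$ with $0\leq i<l$. So one definable family contains all clopen subsets of $\OO$. In other words, we may quantify over subsets of $\OO/\pi^l\OO$, uniformly in $l$.

For $x\in\OO$ let $I_l(x)$ be the least subset of $\OO/\pi^l\OO$ which contains $0$, and contains $y+1$ whenever it contains $y$ and $y$ is not the class of $x$. This is definable uniformly in $l$ and $x$. If $x\in\N$ then $I_l(x)$ consists of the classes of $0,\dots,x$ for all large $l$. If $x\notin\N$ then $|I_l(x)|\to\infty$. Hence $x\in\N$ if and only if there is $m$ such that, for all $l\geq m$, reduction modulo $\pi^m$ is injective on $I_l(x)$. So $\N$ and $\Z$ are definable.
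\end{proof}

For the rest of this section we work in an $\aleph_1$-saturated elementary extension $\MM$ of $M$, keeping the symbols $K$, $\OO$ and $\Gamma$. An element of $\Gamma$ is \emph{infinite} if it exceeds every standard integer, and $\pi^m\OO$ stands for $\{x:v(x)\geq m\}$. Every ball in $K$ still has $q$ children. Non-empty definable subsets of $\Gamma$ have a least element if bounded below and a greatest element if bounded above. Lemma \ref{groups}(3) transfers, with a standard $C$, to any $\MM$-definable family of bounded sets each of which is a union of balls of a single level.

We use the following pigeonhole principle several times.

\medskip
\noindent (P) Let $\mathcal G$ be a non-empty set of balls, each of which contains a ball from $\mathcal A_1\cup\dots\cup\mathcal A_s$. Then there are $i$ and $B\in\mathcal G$ such that every member of $\mathcal G$ inside $B$ contains a ball from $\mathcal A_i$.
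\medskip

\noindent Otherwise we could shrink a member of $\mathcal G$ successively so as to avoid each $\mathcal A_i$.

Now let $f$ be an $\MM$-definable function from the sub-balls of $\OO$ to $\Gamma$. Call a sub-ball \emph{split} if $f$ is not constant on its children. Let $\mathcal G$ be a non-empty set of sub-balls of $\OO$, not necessarily definable, which contains the children of each of its members. Call its members \emph{good}. A level $l\geq\ell(B)$ is \emph{safe} for $B$ if all sub-balls of $B$ of level at most $l$ are good. The idea of storing information in the successive approximations to one point, which appears at the end of the next proof, comes from \cite{H} and \cite{HT}.

\begin{lem}\label{core}
Under assumptions (I) and (II), some good ball $B$ contains no split ball whose level is safe for $B$.
\end{lem}

\begin{proof}
Suppose not. We show that $M$ has landmarks, contradicting (I) by Lemma \ref{landmarks}.

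\medskip
\noindent\emph{Case 1: there are $n<\omega$ and a good $B_0$ such that every good $B\subseteq B_0$ contains at most $n$ split balls of each level which is safe for $B$.}

Let $k<\omega$ and let $B\subseteq B_0$ be good. Each of the finitely many sub-balls $B'$ of $B$ of depth $k$ is good, so it contains a split ball of a level safe for $B'$. The least of these levels is safe for $B$. Hence the least $l\geq\ell(B)+k$ such that $B$ contains a split ball of level $l$ exists and is safe for $B$. Assign to $B$ its sub-balls of depth $k$ which contain a split ball of level $l$. There are between $1$ and $n$ of them, and the assignment is definable uniformly in $k$. All sub-balls of $B_0$ of depth at most $k$ are good. So an affine bijection from $B_0$ to $\OO$ gives landmarks.

\medskip
\noindent\emph{Case 2: otherwise.}

For $l\geq1$ let $H_l$ be the union of those sub-balls of $\OO$ of level $l$ at which $f$ is least among the children of their parent. A sub-ball of level $l-1$ is split exactly when $H_l$ is not constant on it. Call a child of a split ball a \emph{site}. Let $C$ be given by Lemma \ref{groups}(3) for the family of all sets $H_l\cap B$ with $B$ a ball. Put $c=C+v(p)+1$ and $N=q^{c+C}$.

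Fix $k$ with $1\leq k<\omega$. Let $D,D'$ be sites of levels $l,l'$, and let $W,W'$ be the balls of levels $l-k,l'-k$ containing them. Say $D$ and $D'$ are \emph{similar} if some affine bijection of $K$ takes $D$ to $D'$ and $H_l\cap W$ to $H_{l'}\cap W'$. This is an equivalence relation, definable uniformly in $k$. It has finitely many classes, since an affine map taking $D$ to $\pi^k\OO$ turns $H_l\cap W$ into a subset of $\OO/\pi^k\OO$.

\medskip
\noindent\emph{Claim. A ball $W$ of level $l-k$ contains at most $N$ sites of level $l$ from any one class.}

Let $D\subseteq W$ be a site of level $l$, and translate so that $0\in D$. Let $S$ be the group of maps $g(x)=ux+b$ preserving both $W$ and $H_l\cap W$. The sites of level $l$ in $W$ which are similar to $D$ lie in the $S$-orbit of $D$. The subgroup $S_0$ given by $u\equiv1\pmod{\pi^c}$ has index at most $q^c$. So it is enough to show that $v(b)\geq l-C$ for every $g\in S_0$, for then the $S_0$-orbit of $D$ has at most $q^C$ elements.

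Suppose $g\in S_0$ and $v(b)<l-C$. We have $v(b)\geq l-k$, since $b\in W$. The constant term of $g^p$ is $b(1+u+\dots+u^{p-1})$. It has valuation $v(b)+v(p)$, because $c>v(p)$. Replacing $g$ by $g^p$ finitely many times, we may assume
\[l-C-v(p)\leq v(b)<l-C.\]
For $x\in b\OO\subseteq W$ we then have $g(x)\equiv x+b\pmod{\pi^l}$. So $H_l\cap b\OO$ is invariant under translation by $b$, and hence under translation by $\pi^Cb\OO$. The ball $\pi^Cb\OO$ has level at most $l-1$, so it contains the parent of $D$. Thus $H_l$ is constant on that parent, although it is split. This proves the claim.

\medskip
Let $\sigma$ be a similarity class. Call a ball $B$ \emph{$\sigma$-framed} if, for some $l\geq\ell(B)+k$, the sites from $\sigma$ of level $l$ in $B$ number at most $qN$ and are found in at least two children of $B$. For the least such $l$, call these sites the \emph{anchors} of $B$.

Every good ball contains a good ball which is $\sigma$-framed for some $\sigma$. Indeed, by the hypothesis of Case 2 and the finiteness of the number of classes, it contains a good $B$ which contains more than $N$ sites from one class $\sigma$, all of one level $l$, with $l-1$ safe for $B$. Let $B'$ be a sub-ball of $B$ of greatest level which contains more than $N$ sites from $\sigma$ of level $l$. By the claim $\ell(B')<l-k$, and so $B'$ is good. Each child of $B'$ contains at most $N$ of these sites, so $B'$ is $\sigma$-framed. By (P) we may now fix $\sigma$ and a good $B_0$ such that every good sub-ball of $B_0$ contains a good $\sigma$-framed ball.

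Let $B$ be $\sigma$-framed and let $z\in B$. A \emph{reading} of $z$ in $B$ is the class in $\OO/\pi^k\OO$ of an element
\[\frac{z-a}{a'-a},\]
where $a$ and $a'$ belong to anchors in different children of $B$. Since $v(a'-a)=\ell(B)$, this class depends only on the two anchors and on the sub-ball of depth $k$ containing $z$. So $z$ has at most $(qN)^2$ readings in $B$. Also, for each $x\in\OO/\pi^k\OO$, there is a sub-ball of $B$ of depth $k$ all of whose points have $x$ as a reading.

List $\OO/\pi^k\OO$ as $x_1,\dots,x_s$. Given a good $B_{i-1}\subseteq B_0$, choose a good $\sigma$-framed ball inside it, and let $B_i$ be a sub-ball of depth $k$ of that framed ball whose points have reading $x_i$. Then $B_i$ is good. Choose $z\in B_s$. For $x\in\OO/\pi^k\OO$ let $\tau(x)$ be the least level of a $\sigma$-framed sub-ball of $\OO$ which contains $z$ and in which $z$ has reading $x$. By construction $\tau$ is defined everywhere, and its fibres have at most $(qN)^2$ elements. As $N$ does not depend on $k$, one formula defines $\tau$ for all $k$. Its parameters are $k$, $z$, a site from $\sigma$ and the parameters of $f$.

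Finally take $k=2k'$. To a ball $B\subseteq\OO$ of level at most $k'$ assign those sub-balls of depth $k'$ in which the least value of $\tau$ on $B$ is attained. This gives landmarks.
\end{proof}

\section{The dichotomy}

\begin{thm}\label{porous}
Suppose (I) holds. For every definable family of closed subsets of $K^n$ there is $k<\omega$ such that, for every member $X$, every ball has a sub-ball of depth $k$ on which $X$ is constant.
\end{thm}

\begin{proof}
By passing to $M_F$ as in the introduction, we may assume (II). For each $n$ it is enough to prove that, for a definable family of clopen subsets of $\OO^n$, there is $k$ such that each member is constant on some sub-ball of $\OO^n$ of level $k$. Indeed, this applies to the sets $(t^{-1}(X-a)\cap\OO^n)+\pi^m\OO^n$ with $m\geq0$. For fixed $X$, $a$ and $t$, one ball works for infinitely many $m$, and then it works for the closed set $t^{-1}(X-a)$.

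Let $n=1$ and suppose there is no such $k$. In $\MM$ the family then has a member $X$ which is constant on no sub-ball of $\OO$ of finite level. We apply Lemma \ref{core} twice.

For $B\subseteq\OO$ let $j(B)$ be the least level of a sub-ball of $B$ on which $X$ is constant. Call $B$ good if $j(B)-\ell(B)$ is infinite. Then $\OO$ is good. Passing to a sub-ball does not decrease $j$. So children of good balls are good, and a level $l\geq\ell(B)$ is safe for $B$ whenever $j(B)-l$ is infinite. Let $B_0$ be given by Lemma \ref{core} for the function $j$, and put $j_0=j(B_0)$. Call a sub-ball $B$ of $B_0$ \emph{large} if $j_0-\ell(B)$ is infinite. No large ball is split, and the value of $j$ at a large ball is the least of its values at the children. By induction on the level, $j(B)=j_0$ for every large $B$.

Thus every large ball contains a ball of level $j_0$ on which $X$ is constant. By (P) we may shrink $B_0$ to a large ball, and replace $X$ by its complement if necessary, so that every large ball contains a ball of level $j_0$ lying in $X$. Let $H$ be the union of the balls of level $j_0$ lying in $X\cap B_0$. Then
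\begin{equation}\label{eqH}
H\text{ meets every large ball and contains none.}
\end{equation}

For $a,b\in H$ let $r(a,b)$ be the greatest $r\leq j_0$ such that $H-a$ and $H-b$ have the same intersection with $\pi^{j_0-r}\OO$. For each $r<\omega$, the condition $r(a,b)\geq r$ defines an equivalence relation on $H$ with finitely many classes, each a union of balls of level $j_0$. By (P) there are large balls $B_0\supseteq B_1\supseteq\cdots$ and classes $H=E_0\supseteq E_1\supseteq\cdots$ of these relations such that $E_r$ meets every large sub-ball of $B_r$. By saturation there are a point $a\in\bigcap_rE_r$ and a large ball $B'\subseteq\bigcap_rB_r$.

Let $h(B)$ be the greatest value of $r(a,b)$ for $b\in H\cap B$, or $-1$ if $H\cap B$ is empty. The value of $h$ at a ball is the greatest of its values at the children, and $h$ is infinite at every large sub-ball of $B'$. Apply Lemma \ref{core} to $h$, taking the large sub-balls of $B'$ as the good balls. As before we obtain a large $B''\subseteq B'$ such that $h$ takes one infinite value $h_0$ at all large sub-balls of $B''$.

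Choose a large $B\subseteq B''$ with $\ell(B)\geq j_0-h_0$. There are $b,b'\in H$ in different children of $B$ with $r(a,b)=r(a,b')=h_0$. Then $(H\cap B)-b=(H\cap B)-b'$, and $v(b'-b)=\ell(B)$. By Lemma \ref{groups}(3), $H\cap B$ is a union of sub-balls of $B$ of some finite depth. These are large, which contradicts (\ref{eqH}). This proves the theorem for $n=1$.

We return to $M$. Suppose the theorem holds for $n$, and let $X$ range over a definable family of clopen subsets of $\OO^n\times\OO$. Let $k_1$ work for the family of fibres $X_x\subseteq\OO$. As $D$ ranges over the sub-balls of $\OO$ of level $k_1$, the $2q^{k_1}$ clopen sets
\[\{x\in\OO^n:D\subseteq X_x\},\qquad\{x\in\OO^n:D\cap X_x=\emptyset\}\]
cover $\OO^n$. They belong to one definable family. Applying the theorem to them in turn, we find a ball $B\subseteq\OO^n$, of level bounded independently of $X$, on which all of them are constant. One of them contains $B$. So $X$ is constant on some $B\times D$, and this contains a ball of bounded level.
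\end{proof}

\begin{lem}\label{atoms}
Suppose (I) holds. For any ranking of $\OO^n$, every ball $B_0\subseteq\OO^n$ contains a ball which lies in one atom.
\end{lem}

\begin{proof}
Suppose not. For each sub-ball $B$ of $B_0$ there is then a least $m$ such that $B$ meets two $\sim_m$-classes. Let $Y_B$ be the set of $\preceq_m$-least points of $B$. It is a non-empty clopen proper subset of $B$. Let $X_k$ be the union of the sets $Y_B$ over the sub-balls $B$ of $B_0$ of depth $k$. The sets $X_k$ form a definable family of closed sets, and $X_k$ is constant on no sub-ball of $B_0$ of depth $k$. This contradicts Theorem \ref{porous}.
\end{proof}

\begin{thm}\label{main}
Let $M$ be any expansion of a finite extension $K$ of $\Q_p$. Then these conditions are equivalent:

(1) $\Z$ is not definable in $M$,

(2) some closed subset of some $K^n$ is not definable in $M$,

(3) every set definable in $M^\circ$ has interior or is nowhere dense,

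(4) for every family of subsets of $K^n$ definable in $M^\circ$ there is $k<\omega$ such that, for every member $X$, every ball has a sub-ball of depth $k$ on which $X$ is constant.
\end{thm}

\begin{proof}
Assume (1), and let $X$ be definable in $M^\circ$ and dense in some ball. After an affine change of variables this ball is $\OO^n$. By Theorem \ref{ranked}, $X\cap\OO^n$ is a union of atoms of a ranking. By Lemma \ref{atoms} some atom contains a ball. That ball meets $X$, so it lies in $X$. This gives (3).

Still assuming (1), let $X$ range over a family definable in $M^\circ$. Apply Theorem \ref{porous} to the closures of $X$ and of $K^n\setminus X$. In any ball we get a sub-ball $B$ of bounded depth on which both closures are constant. By (3) they cannot both contain $B$, so $X$ is constant on $B$. This gives (4). Clearly (4) implies (3).

The set $Z=\{(i,p^{-i}):i\in\N\}$ is closed and projects onto $\N$. So (1) implies (2).

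Now assume $\Z$ is definable. Then so are $\N$ and the map $i\mapsto p^i$, since these are definable in the ring $\Z$. So $Z$ is definable, and hence $\Z$ is definable in $M^\circ$. Let $L$ be the $\Z$-span of a $\Z_p$-basis of $\OO$. It is definable in $M^\circ$, countable and dense in $\OO$. So (3) fails.

Given $S\subseteq\N$, put $c=\sum_{i\in S}p^i$. Then $i\in S$ if and only if $c$ is not congruent modulo $p^{i+1}$ to a natural number below $p^i$. So every subset of $\N$ is definable, and hence so is every subset of $\N^2\times L^n$. Every open subset of $K^n$ is a union of balls $p^{-i}z+p^j\OO^n$ with $(i,j,z)\in\N^2\times L^n$. So (2) fails.
\end{proof}

The next corollary is in the spirit of Friedman and Miller's results on sparse subsets of the real line \cite{FM}. It shows that (I) does not prevent an expansion by open sets from interpreting arithmetic.

\begin{cor}\label{gamma}
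If (I) holds, then $\Z$ is not definable in the expansion of $M^\circ$ by the preimages under $v$ of all subsets of all $\Gamma^n$.
\end{cor}

\begin{proof}
The proof of (1)$\Rightarrow$(3) shows that $M^\sharp$ is noiseless. So it does not define $L$, and hence it does not define $\Z$. Rank $\OO^n$ by letting $\preceq_m$ compare the tuples $(\min(v(x_i),m))_{i\leq n}$ lexicographically. Every set $\{x:(v(x_1),\dots,v(x_n))\in S\}$ with $S\subseteq\Gamma_{\geq0}^n$ is a union of atoms. Treating each choice of signs separately, we see that $M^\sharp$ defines every subset of $\Gamma^n$.
\end{proof}

We also obtain a form of \cite[Corollary 3.2]{BH} in which noiselessness is no longer a hypothesis.

\begin{cor}
Let $M$ be an expansion of $K$ by closed sets and let $M^*$ expand $M$. Suppose that for each $n$ there is a dense $D_n\subseteq K^n$ such that every subset of $K^n$ definable in $M^*$ agrees on $D_n$ with a set definable in $M$. Then $M$ and $M^*$ define the same open sets.
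\end{cor}

\begin{proof}
By Theorem \ref{main}, either $M$ defines all open sets or $M$ is noiseless. Assume the latter, and let $U\subseteq K^n$ be open and definable in $M^*$. Following the proof of \cite[Theorem 2.3]{BH}, put $V=\{(a,t):t\neq0,\ a+t\OO^n\subseteq U\}$. This set is clopen in $K^n\times K^\times$ and projects onto $U$. So it is enough to define its closure in $M$. Let $Y$ be definable in $M$ and agree with $V$ on $D_{n+1}$. Every ball contains a ball on which $Y$ is constant. Since $D_{n+1}$ is dense, it follows that $V$ and the interior of $Y$ have the same closure.
\end{proof}

\section{Dimension and differentiability}

In this section we assume (I) and (II). Both pass to $M^\circ$, which is its own open core. So in the proofs we may assume $M=M^\circ$.

\begin{lem}\label{order}
Let $E\subseteq\OO$ be closed, nowhere dense and definable. There is a definable linear order on $E$ in which every non-empty intersection of $E$ with a ball is convex and has a least element. There is also a ranking of $\OO$ in which each point of $E$ is an atom.
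\end{lem}

\begin{proof}
By Theorem \ref{porous} there is $k\geq1$ such that every ball has a sub-ball of depth $k$ disjoint from $E$. Let $C$ be given by Lemma \ref{groups}(3) for the family of all sets $(E\cap B)+\pi^m\OO$, and put $w=C+k$. For a ball $B$ meeting $E$, let $Y_B$ be the union of its sub-balls of depth $w$ which meet $E$. Then $Y_B$ is non-empty and contains no sub-ball of $B$ of depth $C$. So $Y_B+t\neq Y_B$ whenever $v(t)=\ell(B)$.

Fix an order on the residue field. Lemma \ref{label} now orders the children of every ball which meets $E$. Compare two points of $E$ by comparing the children which contain them in the smallest ball containing both. This is a linear order in which each $E\cap B$ is convex. As $E$ is closed, we reach the least element of $E\cap B$ by always descending to the first child which meets $E$. For the ranking, let $\preceq_m$ list the balls of level $m$ meeting $E$ in the induced order, followed by the rest of $\OO$ as one class.
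\end{proof}

For non-empty $X\subseteq K^n$, let $\dim X$ be the greatest $d$ such that some coordinate projection of $X$ to $K^d$ has interior. Put $\dim\emptyset=-\infty$. Theorem \ref{main} gives $\dim\overline X=\dim X$ for $X$ definable in $M^\circ$. Together with the Baire category theorem it also gives
\begin{equation}\label{eqU}
\dim\bigcup_{i<\omega}X_i=\max_{i<\omega}\dim X_i
\end{equation}
whenever each $X_i\subseteq K^n$ is definable in $M^\circ$.

\begin{thm}\label{dim}
(1) Let $X\subseteq K^{n+1}$ be definable in $M^\circ$ and let $Y$ be its projection to $K^n$. If $\dim X_a=i$ for all $a\in Y$, then $\dim X=\dim Y+i$.

(2) If $f:X\to K^{n'}$ is definable in $M^\circ$, then $\dim f(X)\leq\dim X$.
\end{thm}

\begin{proof}
In (1), clearly $\dim Y\leq\dim X\leq\dim Y+1$. Suppose $i=1$. Then $Y$ is the union of the countably many sets $Y_D=\{a:D\subseteq X_a\}$, for $D$ a ball. By (\ref{eqU}) some $Y_D$ has the same dimension as $Y$. Since $Y_D\times D\subseteq X$, we are done.

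Suppose $i=0$, and first assume $\dim Y=0$. We show that $\bigcup_aX_a$ has no interior. By (\ref{eqU}) and scaling we may assume $X\subseteq\OO^{n+1}$. Then $Y\subseteq E^n$ for a closed nowhere dense definable $E\subseteq\OO$. Pull back the ranking of Lemma \ref{order} along each of the first $n$ coordinates, and combine the results with a ranking for $X$ from Theorem \ref{ranked}. Each $\{a\}\times X_a$ is then a union of atoms. By Lemma \ref{project} there is a single ranking of $\OO$ for which every $X_a$ is a union of atoms. If $\bigcup_aX_a$ had interior, then by Lemma \ref{atoms} it would contain a ball lying in one atom. This ball would lie in some $X_a$, which is impossible.

Now let $Y$ be arbitrary, and suppose a projection of $X$ to $e$ coordinates has interior. We must show $\dim Y\geq e$. This is clear unless the last coordinate is among those chosen. So we may assume they are $x_1,\dots,x_{e-1},x_{n+1}$, and that the image contains a product of balls $U\times V$ with $U\subseteq K^{e-1}$. For each $z\in U$, the previous paragraph applied to $X_z$ gives $\dim Y_z\geq1$. So for some $j\in\{e,\dots,n\}$ and some ball $D$, the projection of $Y_z$ to the coordinate $x_j$ contains $D$. By (\ref{eqU}), one pair $(j,D)$ works for all $z$ in some ball. Hence $\dim Y\geq e$.

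For (2), the graph of $f$ has the same dimension as $X$, by $n'$ applications of (1), and $f(X)$ is a coordinate projection of the graph.
\end{proof}

Give $K^n$ the norm $|x|=q^{-v(x)}$. Let $\nu(X,B,k)$ be the number of sub-balls of $B$ of depth $k$ which meet $X$. The \emph{Assouad dimension} of a non-empty set $X$ is the infimum of those $s$ for which $\nu(X,B,k)q^{-sk}$ is bounded independently of $B$ and $k$. It is at least the Hausdorff dimension. The use of powers and linear projections in the next proof goes back to Edgar and Miller \cite{EM} and was developed over the reals in \cite{FHW} and \cite{HM}. The counting step is the usual energy proof of Marstrand's projection theorem.

\begin{thm}\label{assouad}
Let $X$ range over a family of subsets of $K^n$ definable in $M^\circ$, with $\dim X\leq d$, where $d<\omega$. For every $s>d$, the quantity $\nu(X,B,k)q^{-sk}$ is bounded independently of $X$, $B$ and $k$. Consequently the Hausdorff and Assouad dimensions of a non-empty set $X$ definable in $M^\circ$ both equal $\dim X$.
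\end{thm}

\begin{proof}
Coordinate projections are Lipschitz, so $\dim X$ is at most the Hausdorff dimension of $X$. Hence the second statement follows from the first.

Suppose $\nu(X,B,k)q^{-sk}$ is unbounded. Given $X$, $B$ and $k$, choose a sub-ball $B'$ of $B$, of depth $l\leq k$, which maximises $\nu(X,B',k-l)q^{-s(k-l)}$, and replace $(B,k)$ by $(B',k-l)$. The quantity remains unbounded, so $k$ takes arbitrarily large values. Translate and scale $B$ to $\OO^n$, and let $Y$ be the image of $X\cap B$. Pick one point of $Y$ in each ball of level $k$ which meets $Y$, and let $\mu$ be the uniform probability measure on these points. By maximality, every ball of level $l$ with $0\leq l\leq k$ has measure at most $q^{-sl}$.

Fix $m$ such that $e=md+1$ is less than $ms$. Choose independently $y,y'\in Y^m$ with law $\mu^m$, and an $e\times mn$ matrix $A$ over $\OO$ according to Haar measure. For $0\leq l\leq k$, the probability that $\min(v(y-y'),k)=l$ is at most $q^{-msl}$. Given this event, the probability that $Ay\equiv Ay'\pmod{\pi^k}$ is $q^{-e(k-l)}$. So the congruence has probability at most
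\[\sum_{l=0}^kq^{-msl}q^{-e(k-l)}\leq cq^{-ek},\qquad c=(1-q^{e-ms})^{-1}.\]
This bound holds for some fixed $A$. By the Cauchy--Schwarz inequality, $A(Y^m)$ then meets at least a proportion $1/c$ of the balls of level $k$ in $\OO^e$.

On the other hand, $\dim A(Y^m)\leq md<e$ by Theorem \ref{dim}. So the closures of all the sets $A(Y^m)$ belong to a definable family of closed nowhere dense sets. Let $k_0\geq1$ be given for this family by Theorem \ref{porous}. Then $A(Y^m)$ meets at most a proportion $(1-q^{-ek_0})^{\lfloor k/k_0\rfloor}$ of the balls of level $k$ in $\OO^e$. For large $k$ the two estimates are incompatible.
\end{proof}

A function $f$ is \emph{strictly differentiable} at $a$ if there is a $K$-linear map $L$ such that $|f(y)-f(x)-L(y-x)|=o(|y-x|)$ as $x,y\to a$.

\begin{thm}\label{diff}
Let $U\subseteq K^n$ be open and let $f:U\to K$ be definable in $M^\circ$. Then $f$ is strictly differentiable on a dense open subset of $U$.
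\end{thm}

\begin{proof}
By Theorem \ref{main}, a dense definable subset of $U$ contains a dense open set. So it is enough to find a point of strict differentiability in each ball in $U$. We may therefore pass to smaller balls and rescale freely. We also use the following case of Lemma \ref{atoms}.

\medskip
\noindent $(*)$ Let $(g_m)_{m\geq0}$ be a definable family of locally constant functions from $\OO^n$ to $\Gamma\cup\{\infty\}$, or to a fixed finite set. Then every sub-ball of $\OO^n$ contains a ball on which all the $g_m$ are constant.
\medskip

The preimages under $f$ of the countably many balls have nowhere dense boundaries. By the Baire category theorem the points of continuity of $f$ are dense, and so they contain a dense open set. Thus we may assume that $U=\OO^n$ and $f$ is continuous.

Next we show that $f$ is Lipschitz on some ball. Let $\omega_m(x)$ be the least value of $v(f(y)-f(x))$ for $y\in x+p^m\OO^n$. It depends only on the ball $x+p^m\OO^n$. By $(*)$ there is a ball $B$ on which each of these functions has a constant value $\omega_m$. If some $\omega_m$ is $\infty$ then $f$ is constant on a ball, so assume otherwise. Let $e_1,\dots,e_s$ be a $\Z_p$-basis of $\OO^n$. Given $m$, choose $\delta$ with $v(\delta)=\omega_m$ and consider the functions
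\[B\to\OO/p\OO,\qquad x\mapsto\delta^{-1}\bigl(f(x+p^me_i)-f(x)\bigr)\qquad(1\leq i\leq s).\]
Their fibres are closed, are bounded in number, and belong to a definable family independent of $m$. By Theorem \ref{porous}, all these functions are constant on some ball $B_m\subseteq B$ whose level is bounded independently of $m$. For large $m$ we have $B_m+p^m\OO^n=B_m$. For $x\in B_m$, the difference $f(x+p^{m+1}e_i)-f(x)$ is then a sum of $p$ elements of $\delta\OO$ which are congruent modulo $p\delta$. So it lies in $p\delta\OO$. The same follows with $e_i$ replaced by any finite sum of basis vectors and, by continuity, by any element of $\OO^n$. Hence $\omega_{m+1}\geq\omega_m+v(p)$ for all large $m$, and $f$ is Lipschitz on $B$. After rescaling we may assume that $v(f(x)-f(y))\geq v(x-y)$ on $\OO^n$.

Fix $r\geq1$. For $m\geq0$ and $x\in\OO^n$, the formula
\[L_{m,x}(e)=p^{-m}\bigl(f(x+p^me)-f(x)\bigr)\]
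gives a map $\OO^n/p^{r+1}\OO^n\to\OO/p^{r+1}\OO$. This map is unchanged if $p^m$ is replaced by any element of $p^m(1+p^{r+1}\OO)$. So by Fact \ref{ac} the functions $x\mapsto L_{m,x}$ form a definable family as in $(*)$. Hence every sub-ball of $\OO^n$ contains a coset $B$ of some $p^{m_0}\OO^n$ on which, for every $m$, the map $L_m=L_{m,x}$ does not depend on $x$. For $m\geq m_0$ it follows that $L_m$ is additive. So $pL_{m+1}(e)=L_m(pe)=pL_m(e)$, and $L_m$ modulo $p^r$ does not depend on $m\geq m_0$. Thus there is a $\Z_p$-linear map $L^{(r)}:\OO^n\to\OO$ such that
\begin{equation}\label{eqL}
p^{-m}\bigl(f(x+p^me)-f(x)\bigr)\equiv L^{(r)}(e)\pmod{p^r}\qquad(x\in B,\ m\geq m_0,\ e\in\OO^n).
\end{equation}

Choose such balls for $r=1,2,\dots$, each inside the last, and let $a$ lie in all of them. By (\ref{eqL}) at $x=a$, the maps $L^{(r)}$ converge to a $\Z_p$-linear map $L$ with $L\equiv L^{(r)}\pmod{p^r}$. Writing $y-x=p^me$ with $e\in\OO^n\setminus p\OO^n$, we get $|f(y)-f(x)-L(y-x)|=o(|y-x|)$ as $x,y\to a$.

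It remains to show that $L$ is $\OO$-linear. Let $\Lambda\subseteq\OO^{n+1}$ be its graph. By (\ref{eqL}) at $x=a$, the groups $\Lambda+p^r\OO^{n+1}$ belong to one definable family. So $L$ is definable by Lemma \ref{groups}(1). For each $e$, the set $\{t\in\OO:L(te)=tL(e)\}$ is then a definable compact subgroup containing $1$. By Lemma \ref{groups}(2) it contains some $p^i\OO$. Since $L$ is $\Z_p$-linear, it equals $\OO$.
\end{proof}

The partial derivatives of $f$ are again definable in $M^\circ$. So for every $r$, the function $f$ has strictly differentiable partial derivatives up to order $r$ on a dense open set.

\section{Examples}

We first give a $p$-adic counterpart of the criteria for an o-minimal open core in \cite{MS} and \cite{DMS}.

\begin{cor}
Let $M$ be an expansion of $\Q_p$ which defines no infinite discrete subset of $\Q_p$. Then every subset of $\Q_p$ definable in $M^\circ$ has finite boundary.
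\end{cor}

\begin{proof}
The set $\{p^{-i}:i\in\N\}$ is closed and not definable, so (I) holds by Theorem \ref{main}. Hence the boundary $E$ of a set definable in $M^\circ$ is closed and nowhere dense. If $E$ is infinite then it is not discrete, and after a translation we may assume it accumulates at $0$. Order $E\cap\OO$ as in Lemma \ref{order}. The least elements of the non-empty sets $\{x\in E:v(x)=m\}$, for $m\geq0$, form an infinite discrete definable set, contrary to hypothesis.
\end{proof}

Read in the other direction, our results show that many objects define all closed sets. For natural numbers $\alpha$ and $\beta$ of positive valuation, Mariaule \cite{Ma2} proved that the structure in (3) below interprets the ring of integers.

\begin{cor}
The expansion of the field $\Q_p$ by any one of the following defines $\Z$ and every closed subset of every $\Q_p^n$:

(1) a non-empty closed set $X\subseteq\Q_p^n$ whose Assouad dimension exceeds $\dim X$, such as a closed set of non-integer Hausdorff dimension,

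(2) a continuous function $\Z_p^n\to\Q_p$ whose points of non-differentiability are somewhere dense,

(3) the two groups $\alpha^{\Z}$ and $\beta^{\Z}$, where $\alpha,\beta\in\Q_p^\times$ are multiplicatively independent and have non-zero valuation.
\end{cor}

\begin{proof}
In each case the new sets are definable in the open core. By Theorem \ref{main} it is enough to show that (I) fails. For (1) and (2) this follows from Theorems \ref{assouad} and \ref{diff}. In (3), the element $\alpha^{v(\beta)}\beta^{-v(\alpha)}$ is a unit of infinite order, so its powers are dense in an open subgroup of $\Z_p^\times$. Thus $\alpha^{\Z}\beta^{\Z}$ is countable and somewhere dense, and Theorem \ref{main} applies.
\end{proof}

Finally, neither of the restrictions in our theorems can be removed. In Theorem \ref{main} one cannot replace $M^\circ$ by $M$. For odd $p$, the expansion of $\Q_p$ by $(1+p)^{\Z}$ is NIP by \cite{Ma1}, so it satisfies (I), but its new predicate is dense and codense in $1+p\Z_p$.

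In Section 5 one cannot omit (II). If $K\neq\Q_p$ then $(K,\Q_p)$ is interpretable in the field $\Q_p$, so it satisfies (I). Yet $\Q_p$ is a closed nowhere dense subset of $K$ of Hausdorff dimension $1/[K:\Q_p]$. Definable subfields are the only obstruction, since under (I) alone the results of Section 5 apply to $M_F$. In particular, the Hausdorff and Assouad dimensions of a non-empty set definable in $M^\circ$ are then equal, and their common value is an integer multiple of $1/[K:F]$.

\end{document}
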